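\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\KK}{\mathbb K}
\renewcommand{\H}{\mathcal H}\newcommand{\bH}{\mathbf H}
\newcommand{\W}{\mathcal W}\newcommand{\BS}{\mathfrak S}
\newcommand{\lam}{\lambda}\newcommand{\blam}{\bar\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e}\newcommand{\bi}{\mathbf i}\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\rad}{rad}\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Std}{Std}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\lcm}{lcm}\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title[Integral Specht modules]{Integral Specht modules and simple modules for the Hecke algebras of type $G(r,p,n)$}
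\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Specht modules for the Hecke algebra of type $G(r,p,n)$ over its generic ground ring, without inverting $p$. Their specializations give the simple modules, their labels and their number in every characteristic. The algebra is skew cellular over this ring for all $n$ if and only if $p$ is $1$, $4$ or a prime. In particular, the Iwahori--Hecke algebra of type $D_n$ is cellular over $\Z[q,q^{-1}]$.
\end{abstract}

\maketitle

\section{Introduction}

Fix positive integers $p,d,n$. Put $r=pd$, $\eps=\exp(2\pi\sqrt{-1}/p)$ and
$$R=\Z[\eps][q^{\pm1},x_1^{\pm1},\dots,x_d^{\pm1}].$$
For a commutative $R$-algebra $K$, the Ariki--Koike algebra $\H_K(r,n)$ is generated by $T_0,\dots,T_{n-1}$, subject to the braid relations of type $B_n$ and
$$\prod_{i=1}^d(T_0^p-x_i^p)=0,\qquad (T_i+1)(T_i-q)=0\quad(1\le i<n).$$
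The Hecke algebra $\H_K(r,p,n)$ of type $G(r,p,n)$ is its subalgebra generated by $T_0^p$, $T_0^{-1}T_1T_0$ and $T_1,\dots,T_{n-1}$; see \cite{A1}, \cite{AK}, \cite{BM}. Any field in which $u^p-1$ splits, with any non-zero values of $q$ and the $x_i$, can serve as $K$. Its characteristic may divide $p$.

For Ariki--Koike algebras, a single family of Specht modules with bilinear forms is defined over the generic ring. Over each field, their non-zero quotients by the radicals of the forms are the simple modules (\cite{DJM}, \cite{GL}). The labels and the number of these quotients are known from \cite{A2}, \cite{AM}, \cite{DM}.

For $G(r,p,n)$, Genet and Jacon \cite{GJ} parameterized the simple modules over $\mathbb C$. Hu \cite[Theorems 4.1, 4.2, 5.2, 5.3]{Hu} parameterized and counted them over splitting fields of characteristic prime to $p$, for $q\ne1$. There they appear as unspecified summands of restricted modules. Hu, Mathas and Rostam \cite{HMR} later constructed them from a skew cellular basis of the quiver Hecke presentation, again with $p$ invertible. For type $D_n$, Geck's cellular basis \cite{Ge} requires $2$ to be invertible.

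In this paper we show that the parameterization comes from one family of Specht modules over $R$ itself, for every $p$. Theorem \ref{main1} constructs the simple modules over all the fields above from this family, with a unitriangular decomposition matrix. Theorem \ref{main2} gives non-recursive labels and one formula for their number, for all parameters with $q\ne1$. The strongest possible form of such a result would be a skew cellular basis over $R$. Theorem \ref{main3} shows that one exists for all $n$ exactly when $p$ is $1$, $4$ or a prime. For $p=2$ it is cellular, which removes the bad prime from Geck's theorem in type $D_n$.

Section 2 adapts the weighted algebras of Webster (\cite{W1}, \cite{W2}) and Bowman \cite{Bo}, using a description by divisibility conditions as in \cite{GKV}. The main new step is in Section 3. It gives the Ariki--Koike algebra an affine cell structure, in the sense of \cite{KX}, which is symmetric in the cyclotomic parameters.

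We use the following conventions. Put $X_1=T_0$ and $X_{i+1}=q^{-1}T_iX_iT_i$. Let $*$ be the anti-involution fixing every $T_i$. Grade $\H_K(r,n)$ by $\Z/p\Z$, with $\deg T_0=1$ and $\deg T_i=0$ for $i>0$. The basis $\{X^aT_w\}$ of \cite{AK} shows that $\H_K(r,p,n)$ is the component of degree zero. Let $\mathcal P_n$ be the set of $r$-multipartitions of $n$. Given parameters $Q_1,\dots,Q_r$, the node $(i,j,c)$ has \emph{content} $j-i$ and \emph{residue} $Q_cq^{j-i}$. For a partition $\nu$, let $\gamma_k(\nu)$ be its number of nodes of content $k$.

\section{Weighted filtrations of Ariki--Koike algebras}

In Sections 2 and 3, $Q_1,\dots,Q_r$ are indeterminates of degree $1$. Put $\KK=\mathbb Q(q,Q_1,\dots,Q_r)$ and $F(u)=\prod_c(u-Q_c)$.

A \emph{weighting} is a map $\theta:\{1,\dots,r\}\to[0,1)$, and its non-empty fibres are its \emph{clusters}. For a value $b$ of $\theta$ put $F_b(u)=\prod_{\theta_c=b}(u-Q_c)$. Let $B_\theta$ be the polynomial ring over $\Z[q^{\pm1}]$ in the coefficients of the $F_b$. Let $\bH_\theta$ be the Ariki--Koike algebra over $B_\theta$ with cyclotomic relation $F(T_0)=0$. It is $\Z$-graded. By \cite{AK} it is free of rank $r^nn!$, and
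$$\KK\otimes\bH_\theta=\bigoplus_{\lam\in\mathcal P_n}M_\lam .$$
Here $M_\lam$ is a matrix algebra. Its simple module has a basis indexed by the set $\Std(\lam)$ of standard tableaux, on which $X_l$ acts by the residue of the node containing $l$.

The \emph{position} of $(i,j,c)$ is $\theta_c+j-i$. Let $v_\theta(\lam)$ be the multiset of positions of the nodes of $\lam$. Order multisets of $n$ real numbers by comparing their increasing arrangements coordinatewise. A subset $Y\subseteq\mathcal P_n$ is a \emph{lower set} if $\lam\in Y$ and $v_\theta(\mu)\le v_\theta(\lam)$ imply $\mu\in Y$. Put $\bH_\theta(Y)=\bH_\theta\cap\bigoplus_{\lam\in Y}M_\lam$, and define the \emph{layer}
$$L_v=\bH_\theta(\{\lam:v_\theta(\lam)\le v\})\big/\bH_\theta(\{\lam:v_\theta(\lam)<v\}).$$

\begin{dfn}
Let $C$ be a commutative graded algebra over the ground ring. A graded bimodule with involution is a \emph{$C$-cell} if it has the form $V\otimes_CV$, where $V$ is a graded module over the Hecke algebra with scalars extended to $C$, free over $C$ on homogeneous elements $\xi_s$ of degrees $d_s$, and
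$$h(x\otimes y)h'=hx\otimes h'^*y,\qquad (x\otimes y)^*=y\otimes x,\qquad \deg(\xi_s\otimes\xi_t)=d_s+d_t+\kappa$$
for a constant $\kappa$.
\end{dfn}

\begin{prop}\label{layers}
Let $\theta$ be a weighting.

1) There is a homogeneous $B_\theta$-basis $\bigsqcup_v\mathcal B_v$ of $\bH_\theta$ such that, for each lower set $Y$, the ideal $\bH_\theta(Y)$ is spanned by the $\mathcal B_v$ with $v\in v_\theta(Y)$.

2) Let $b$ be a value of $\theta$ and $k\in\Z$. There are homogeneous bimodule endomorphisms of $L_v$, commuting with $*$, which act on each summand $M_\lam$ of $\KK\otimes L_v$ as the coefficients of $\prod_{\theta_c=b}(u-Q_c)^{\gamma_k(\lam^{(c)})}$.

3) If exactly one $\lam$ has $v_\theta(\lam)=v$, then $L_v$ is a $B_\theta$-cell.
\end{prop}

The proof occupies the rest of this section. Put $P=B_\theta[X_1,\dots,X_n]$ and $\partial_{ij}=(X_i-X_j)^{-1}(1-s_{ij})$ for $i<j$. Let $\mathcal N=\bigoplus_{w\in\BS_n}P\partial_w$ be the nil-Hecke algebra. Each of its elements is uniquely of the form $\sum_wf_ww$ with $f_w\in P[\Delta^{-1}]$, where $\Delta=\prod_{i<j}(X_i-X_j)$.

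On $\mathbb R^n$, with coordinates $z_i$, consider the following affine functions $h$ and attached polynomials $p_h$:
$$h=z_i-b,\quad p_h=F_b(X_i);\qquad h=z_i-z_j-1\ (i\ne j),\quad p_h=X_i-qX_j .$$
Their zero sets are the \emph{walls}, and the components of the complement of the walls are the \emph{chambers}. The hyperplanes $z_i=z_j$ are the \emph{mirrors}. A point is \emph{generic} if it lies on no wall or mirror. For generic $\bx,\by$ put
$$\omega(\by,\bx)=\prod_{h(\bx)<0<h(\by)}p_h,\qquad
\W(\by,\bx)=\Bigl\{\sum_wf_ww\in\mathcal N\Bigm|\omega(\by,w\bx)\text{ divides }f_w\text{ for all }w\Bigr\}.$$
Since $\omega(\by',\bx)$ divides $\omega(\by',\by)\omega(\by,\bx)$, these spaces are the morphisms $\bx\to\by$ of a category. Points in one chamber are isomorphic, and so are $\bx$ and $w\bx$.

Let $\pi$ be a path from $\bx$ to $\by$ which crosses walls and mirrors one at a time. Define $[\pi]\in\W(\by,\bx)$ by composing the following operators along $\pi$: $p_h$ when $h$ becomes positive, $1$ when $h$ becomes negative, and $\partial_{ij}$ at the mirror $z_i=z_j$. Call $\pi$ \emph{taut} if it crosses no wall or mirror twice.

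\begin{lem}\label{basis}
For each $w\in\BS_n$ choose a taut path $\pi_w$ from $w\bx$ to $\by$. The elements $[\pi_w]w$ form a basis of $\W(\by,\bx)$, both as a left and as a right $P$-module.
\end{lem}

\begin{proof}
We may assume that $\bx$ and $\by$ have increasing coordinates. The mirrors crossed by $\pi_w$ then give a reduced word for $w$. Expanding the $\partial_{ij}$ gives
$$[\pi_w]w\in\pm\,\omega(\by,w\bx)\partial_w+\sum_{w'<w}P\partial_{w'} .$$
Suppose that $\sum g_w\partial_w\in\W(\by,\bx)$ and that $w$ is maximal with $g_w\ne0$. Then $\omega(\by,w\bx)$ divides $g_w$ in $P$, because it is prime to $\Delta$. Induction on the Bruhat order proves both assertions.
\end{proof}

Let $\phi\mapsto\phi^t$ be the anti-involution which fixes $P$ and sends $w$ to $\sgn(w)w^{-1}$. Put $\omega_\bx=\prod_{h(\bx)>0}p_h$, and set $\phi^*=\omega_\bx\phi^t\omega_\by^{-1}$ for $\phi\in\W(\by,\bx)$. Checking one crossing at a time shows that $[\pi]^*$ is the operator of the reversed path. So $*$ is an anti-involution of the category.

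Put $\rho=(1,2,\dots,n)$ and $\be=2\rho$. The straight path from $s_i\be$ to $\be$ gives the operator $(X_{i+1}-qX_i)\partial_{i,i+1}$. This is $T_i-q$ in the faithful polynomial representation of the affine Hecke algebra. By Lemma \ref{basis},
$$\W(\be,\be)=\widehat H:=\bigoplus_wPT_w,\qquad \bH_\theta=\widehat H/(F(X_1)),$$
and the two meanings of $*$ agree. Let $J(\bx)$ be the image in $\bH_\theta$ of the ideal $\W(\be,\bx)\W(\bx,\be)$.

\begin{lem}\label{unbounded}
If some coordinate is not bounded below on the chamber of $\bx$, then $J(\bx)=0$.
\end{lem}

\begin{proof}
We may assume that $\bx$ is increasing and that its first coordinate is less than $-n$. Then there is $k\ge1$ such that its first $k$ coordinates are negative, and each of the others exceeds them by more than $1$. Let $\by$ be obtained from $\be$ by subtracting $2n+1$ from the first $k$ coordinates. Let $\W'$ denote the morphisms involving only permutations in $\BS_k\times\BS_{n-k}$.

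Write $w=w_2w_1$, where $w_1$ is in this subgroup and $w_2$ is a minimal coset representative. Join $w\bx$, $w_2\by$, $w_2\be$, $\be$ by taut paths. The second path crosses only the walls $z_i=b$ of the first group of coordinates. The third crosses only hyperplanes involving both groups. The first crosses neither kind, so the whole path is taut. Lemma \ref{basis} and the involution give
$$\W(\be,\bx)=\widehat H\,F(X_1)\cdots F(X_k)\,\W'(\by,\bx),\qquad \W(\bx,\be)=\W'(\bx,\by)\widehat H .$$
As $\W'(\by,\by)=\W'(\be,\be)\subseteq\widehat H$, the lemma follows.
\end{proof}

\noindent{\bf Proof of Proposition \ref{layers}}:
A chamber is closed under coordinatewise minimum. If it is bounded below, its closure therefore has a least point. The coordinates of this point lie in $\Theta=\bigcup_c(\theta_c+\Z)$, since those outside $\Theta$ could all be lowered together. Let $\mathcal V$ be the finite set of multisets of coordinates of least points. For $v\in\mathcal V$ let $J_{\le v}$ and $J_{<v}$ be the sums of the $J(\bx)$ over the chambers with least point $\le v$ and $<v$, respectively. The $J_{\le v}$ add up to $J(\be)=\bH_\theta$.

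\smallskip\noindent{\it Step 1: generators for $J_{\le v}/J_{<v}$.}
For each ordering $\bi$ of $v$ put $\bx_\bi=\bi+\delta\rho$, where $\delta>0$ is small. Up to permutation, every chamber with least point $v$ contains some $\bx_\bi$. Hence $J_{\le v}=J_{<v}+\sum_\bi J(\bx_\bi)$.

Let $\widehat A\subseteq\bigoplus_{\bi,\bj}\W(\bx_\bi,\bx_\bj)$ be the $B_\theta$-algebra generated by the identities $1_\bi$, the elements $y_l1_\bi=q^{-\lfloor i_l\rfloor}X_l1_\bi$, and the morphisms $\bx_\bi\to\bx_{s_l\bi}$ given by
$$\psi_l1_\bi=\begin{cases}\partial_{l,l+1},&i_l=i_{l+1},\\ (X_{l+1}-qX_l)s_l,&i_l=i_{l+1}+1,\\ s_l,&\text{otherwise.}\end{cases}$$
Up to powers of $q$, these are the generators in the faithful polynomial representation \cite{KL} of the quiver Hecke algebra of $v$. The quiver has vertex set $\Theta$ and is a union of copies of $A_\infty$.

If $\bi=w\bj$, a reduced word for $w$ gives a taut path from $w\bx_\bj$ to $\bx_\bi$ near $\bi$. The corresponding morphism in Lemma \ref{basis} is $\pm\psi_w1_\bj$. This path crosses only hyperplanes through $\bi$, and none of those separates $\bx_\bi$ from $\be$. Let $U_\bi$ be the operator of a taut path from $\bx_\bi$ to $\be$, and put $U=\sum U_\bi$. Lemma \ref{basis} now gives
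$$M:=\bigoplus_\bi\W(\be,\bx_\bi)=U\widehat A,\qquad M^*=\widehat AU^*.$$

Let $A$ be the quotient of $\widehat A$ by the relations $F_b(y_1)1_\bi=0$ if $i_1$ is a value $b$ of $\theta$, and $1_\bi=0$ otherwise. The left side of each relation factors through the point obtained from $\bx_\bi$ by changing the first coordinate to $i_1-\delta$. The closure of its chamber contains $\bi-(\delta,0,\dots,0)$. So that chamber is not bounded below, or has least point $<v$. Using Lemma \ref{unbounded}, we get surjections
\begin{equation}\label{surj}
A\longrightarrow M\otimes_{\widehat A}A\otimes_{\widehat A}M^*\longrightarrow J_{\le v}/J_{<v},\qquad a\longmapsto UaU^*,
\end{equation}
and the second is a bimodule map.

\smallskip\noindent{\it Step 2: ranks.}
After rescaling the $\psi_l$, the relations of $A$ do not involve $q$. Setting the coefficients of positive degree of the $F_b$ to zero gives a cyclotomic quiver Hecke algebra $\bar A$ over $\Z$. We can regard it as being of type $A_\infty$, by placing the components of $\Theta$ far apart.

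We use the following result of \cite{BK} and \cite{HM}. Over any field, $\bar A$ is cellular, with one cell for each $\lam$ such that $v_\theta(\lam)=v$. Its basis is indexed by pairs of standard $\lam$-tableaux, and a pair with position sequences $\bi,\bj$ gives an element of $1_\bi\bar A1_\bj$.

Each graded piece of $\bar A$ is finitely generated. It follows that $\bar A$ is free over $\Z$ of rank $\sum_{v_\theta(\lam)=v}|\Std(\lam)|^2$. By the graded Nakayama lemma, $A$ is spanned over $B_\theta$ by this many homogeneous elements of the spaces $1_\bi A1_\bj$. Let $\mathcal B_v$ consist of their images $UaU^*$ in $\bH_\theta$. Together the $\mathcal B_v$ span $\bH_\theta$ and have at most $r^nn!$ elements. So they form a basis, and the maps \eqref{surj} are bijective.

\smallskip\noindent{\it Step 3: eigenvalues.}
We claim that if $i_l\in b+\Z$, then the eigenvalues of $y_l$ on $1_\bi(\overline{\KK}\otimes A)$ are roots of $F_b$. Take a joint generalized eigenspace which violates this, with $l$ minimal. The relations of $A$ force $l>1$. If $i_{l-1}\in b+\Z$, then $y_{l-1}$ and $y_l$ have different eigenvalues on it. Apply $\psi_{l-1}$ if $i_{l-1}\ne i_l$, and $s_{l-1}=1-(X_{l-1}-X_l)\psi_{l-1}$ otherwise. This operator is injective on the eigenspace and interchanges the places $l-1$ and $l$, contrary to minimality.

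The symmetric polynomials in the $X_l$ act on $J_{\le v}/J_{<v}$ through $A$. The elements $Q_cq^k$ are distinct, so by the claim $M_\lam$ can occur in this quotient only if $v=v_\theta(\lam)$. The sums of the ideals $J_{\le v}$ are direct summands of $\bH_\theta$ as modules, and 1) follows. The coefficients of $\sum_\bi\prod_{l:\,i_l=b+k}(u-y_l)1_\bi$ are central in $A$ and fixed by $*$. Through \eqref{surj} they give the endomorphisms in 2).

\smallskip\noindent{\it Step 4: proof of 3).}
By uniqueness, $\lam$ has a constant value $\nu_b$ on each cluster $\theta^{-1}(b)$. List the nodes of the $\nu_b$ row by row, and repeat the position of each node of $\nu_b$ exactly $|\theta^{-1}(b)|$ times. Let $\bi$ be the resulting sequence, and $\Sigma$ the Young subgroup permuting the repetitions. Consecutive entries of a standard tableau cannot lie on one diagonal of one component. Hence exactly $|\Sigma|$ standard $\lam$-tableaux have position sequence $\bi$.

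Put $\eta=\partial_{w_\Sigma}1_\bi$, where $w_\Sigma$ is the longest element of $\Sigma$. Then $\eta^*=\eta$. The nil-Hecke algebra of $\Sigma$ is a matrix algebra of size $|\Sigma|$. It has a homogeneous idempotent $f$ of rank one with $Af=A\eta$. Over any field $\bar A$ has one cell, so it is a matrix algebra of size $N=|\Std(\lam)|$, and $f$ has rank one in it.

By Nakayama's lemma, $A=A\eta A$, and $A\eta$ is spanned by $N$ elements $a_s\eta$, with each $a_s$ homogeneous in some $1_\bj A1_\bi$. The $N^2$ elements $c_{st}=Ua_s\eta a_t^*U^*$ therefore form a basis of $L_v$. They satisfy $c_{st}^*=c_{ts}$, and their degrees have the required form. Since $\widehat HU\subseteq U\widehat A$, left multiplication changes only $s$, with coefficients independent of $t$. \qed

\section{A symmetric cell structure}

Write $B$ and $\bH$ for $B_\theta$ and $\bH_\theta$ when $\theta=0$. Thus $B$ is generated by the coefficients of $F$.

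For $\lam\in\mathcal P_n$ let $\blam$ be the multiset of its $r$ components. For each partition $\nu$ take a generic monic polynomial $F_\nu(u)$ whose degree is the multiplicity of $\nu$ in $\blam$. Let $B_{\blam}$ be the graded polynomial ring over $\Z[q^{\pm1}]$ in their coefficients. It is a free $B$-algebra through $F=\prod_\nu F_\nu$. Define a homomorphism $\chi_\lam$ on $B_{\blam}$ by
$$F_\nu\longmapsto F^\lam_\nu(u):=\prod_{c:\ \lam^{(c)}=\nu}(u-Q_c).$$

\begin{thm}\label{sym}
There are a total order on the multisets $\blam$ and an increasing chain of graded $*$-stable ideals $J_{\blam}$ of $\bH$, ending in $\bH$, whose successive quotients are $B_{\blam}$-cells $V_{\blam}\otimes_{B_{\blam}}V_{\blam}$. The module $\KK\otimes_{\chi_\lam}V_{\blam}$ is the simple $M_\lam$-module.
\end{thm}

\begin{proof}
Start with the layers of $\theta=0$, arranged in a linear extension of their order. We show how to refine a non-zero layer $L=L_v$ of any weighting $\theta$. Put $Y_v=\{\lam:v_\theta(\lam)=v\}$.

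For a cluster $\theta^{-1}(b)$ of size $\alpha$, the numbers $g_k=\sum_{\theta_c=b}\gamma_k(\lam^{(c)})$ are the same for all $\lam\in Y_v$. For every partition $\nu$, the difference $\gamma_k(\nu)-\gamma_{k+1}(\nu)$ lies in $\{0,1\}$ if $k\ge0$, and in $\{-1,0\}$ if $k<0$. So if $\gamma_{k+1}(\lam^{(c)})$ is constant on the cluster, the values $\gamma_k(\lam^{(c)})$ differ by at most $1$. If $\alpha$ divides every $g_k$, descending induction shows that the components in the cluster are equal and are determined by $v$. If this holds for every cluster, Proposition \ref{layers}(3) applies and we stop.

Otherwise choose a cluster where it fails, and let $k$ be the largest integer with $\alpha\nmid g_k$. Write $g_k=t\alpha+s$ with $0<s<\alpha$. For $\lam\in Y_v$, the number $\gamma_k(\lam^{(c)})$ equals $t+1$ on an $s$-element subset $A(\lam)$ of the cluster, and equals $t$ on the rest.

Divide the polynomial in Proposition \ref{layers}(2) by $F_b^t$. We get a monic polynomial $G$, whose coefficients are endomorphisms of $L$, and which acts on $M_\lam$ as $\prod_{c\in A(\lam)}(u-Q_c)$. Since $L$ is torsion-free, $G$ divides $F_b$.

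Fix an $s$-element subset $S$ of the cluster. Let $\theta'$ be obtained by increasing $\theta$ on $S$ by a small $\delta>0$, so that $b+\delta$ is below $1$ and below all larger values of $\theta$. The ring $B_{\theta'}$ is the universal $B_\theta$-algebra over which $F_b$ has a monic factor of degree $s$. Hence $G$ makes $L$ a $B_{\theta'}$-module, and we have a surjection
$$\varpi:B_{\theta'}\otimes_{B_\theta}L\longrightarrow L$$
of graded bimodules with involution. Its source is a subquotient of $\bH_{\theta'}$. After applying $\KK\otimes_{B_{\theta'}}-$, the map $\varpi$ imposes the relation $G=\prod_{c\in S}(u-Q_c)$. So it becomes the projection onto the $M_\lam$ with $\lam$ in
$$Y_S=\{\lam\in Y_v:A(\lam)=S\}.$$
The module $L$ is torsion-free over the finite extension $B_{\theta'}$ of $B_\theta$. Therefore $\ker\varpi$ consists of all the elements whose components in these $M_\lam$ vanish.

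Rounding $\theta'$-positions down to $\theta$-positions is monotone. So every lower set for $\theta$ is a lower set for $\theta'$. For $\lam\in Y_v$, the number of nodes of $\theta'$-position at least $b+\delta+k$ is a constant plus $|A(\lam)\cap S|$. This number is monotone in $v_{\theta'}(\lam)$, and is largest exactly on $Y_S$. Hence, with $Y=\{\lam:v_\theta(\lam)\le v\}$, both $Y$ and $Y\setminus Y_S$ are lower sets for $\theta'$, and
$$L\cong\bH_{\theta'}(Y)/\bH_{\theta'}(Y\setminus Y_S).$$
By Proposition \ref{layers}(1), $L$ is filtered by layers of $\theta'$, in a linear extension of their order.

Each refinement increases the number of clusters, so the process ends. In a final layer the clusters are exactly the sets of equal components of $\lam$, because different clusters were separated by some $\gamma_k$. Thus its ring $B_\theta$ is $B_{\blam}$. Applying $\KK\otimes_B-$ to this layer gives $\bigoplus_{\bar\mu=\blam}M_\mu$. So each $\blam$ occurs exactly once.
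\end{proof}

The proof attaches to each $\lam$ a sequence of weightings $\theta^0(\lam)=0,\theta^1(\lam),\dots$, each obtained by raising the previous one on $A(\lam)$. Up to a permutation of the indices, these are the weightings met on the way to the cell of $\blam$. Put $v^l(\lam)=v_{\theta^l(\lam)}(\lam)$. The construction gives the following two properties.
\begin{enumerate}
\item[(O1)] If $v^l(\mu)=v^l(\lam)$ for $l<l_0$ and $v^{l_0}(\mu)<v^{l_0}(\lam)$, then $\bar\mu<\blam$.
\item[(O2)] If $\lam^{(c)}\supseteq\lam^{(c')}$, then $\theta^l(\lam)_c\ge\theta^l(\lam)_{c'}$ for all $l$.
\end{enumerate}

The ring $B_{\blam}$ acts on its cell by bimodule endomorphisms, so the product in the cell is $B_{\blam}$-bilinear. As in \cite{GL}, there is then a symmetric invariant form on $V_{\blam}$, with values in $B_{\blam}$, such that $(x\otimes y)z=\langle y,z\rangle x$. The element $\langle\xi_s,\xi_t\rangle$ is homogeneous of degree $d_s+d_t+\kappa$.

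\section{The simple modules and their number}

From now on $Q_1,\dots,Q_r$ are the elements $x_i\eps^k$ of $R$. Multiplication by $\eps$ permutes them. This gives a permutation $\sigma$ of $\mathcal P_n$. For $\lam\in\mathcal P_n$ let $m(\lam)$ be the largest divisor $m$ of $p$ such that every $F_\nu^\lam$ lies in $R[u^m]$. It is the order of the stabilizer of $\lam$ in $\Z/p\Z$.

The map $\chi_\lam:B_{\blam}\to R$ kills the homogeneous elements of degree not divisible by $m(\lam)$. So the $\H_R(r,n)$-module $S^\lam=R\otimes_{\chi_\lam}V_{\blam}$ is graded by $\Z/m(\lam)\Z$.

\begin{dfn}
The \emph{Specht modules} of $\H_R(r,p,n)$ are the components $S^{\lam,j}$, $j\in\Z/m(\lam)\Z$, of $S^\lam$. They are free over $R$.
\end{dfn}

Let $K$ be any field which is an $R$-algebra. Put $D^\lam=S_K^\lam/\rad\langle\,,\rangle$, and let $D^{\lam,j}$ be the image of $S_K^{\lam,j}$ in $D^\lam$.

Write $\lam\equiv\mu$ if $F^\lam_\nu=F^\mu_\nu$ in $K[u]$ for all $\nu$. This means that $\lam$ and $\mu$ differ by a permutation of components whose parameters are equal in $K$. Write $\lam\approx\mu$ if $\sigma^k\lam\equiv\mu$ for some $k$. From each $\approx$-class choose one $\lam$ with $m(\lam)$ maximal. Let $\Lambda_K$ be the set of chosen $\lam$ with $D^\lam\ne0$. Our first two main results are as follows.

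\begin{thm}\label{main1}
The modules $D^{\lam,j}$, for $\lam\in\Lambda_K$ and $j\in\Z/m(\lam)\Z$, are absolutely simple and pairwise non-isomorphic. Every simple $\H_K(r,p,n)$-module is isomorphic to one of them. For $\lam\in\Lambda_K$ we have $[S_K^{\lam,i}:D^{\lam,j}]=\delta_{ij}$, and $[S_K^{\mu,i}:D^{\lam,j}]=0$ unless $\mu\approx\lam$ or $\bar\mu<\blam$.
\end{thm}

\begin{thm}\label{main2}
Suppose that $q\ne1$ in $K$.

1) We have $D^\lam\ne0$ if and only if the following hold in $K$.
\begin{enumerate}
\item[(F0)] If $Q_c=Q_{c'}$, one of $\lam^{(c)},\lam^{(c')}$ contains the other.
\item[(F1)] If $Q_{c'}=q^kQ_c$ with $k>0$, then $\lam^{(c)}_i\ge\lam^{(c')}_{i+k}$ for all $i$.
\item[(F2)] For each $l\ge1$, the residues at the ends of the rows of length $l$ include no complete orbit of $q^\Z$.
\end{enumerate}

2) Let $p'$ be the order of $\eps$ in $K$. For $m\mid p$ put $N_m=0$ if $m\nmid n$ or $q^m=1$. Otherwise let $N_m$ be the number of simple modules of the Ariki--Koike algebra of rank $n/m$ with parameter $q^m$ and cyclotomic polynomial $\prod_i(u^{p/m}-x_i^p)$. Then, with $\varphi$ the Euler function,
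$$\#\Irr\H_K(r,p,n)=\frac1{p'}\sum_{m\mid p}\sum_{t\mid p'}\varphi(m)\varphi(t)\,N_{\lcm(m,t)} .$$
\end{thm}

The numbers $N_m$ are given by \cite{AM}. In type $D_n$, for example, the formula reads $N_1+N_2$ in characteristic $2$ and $(N_1+3N_2)/2$ otherwise.

\medskip\noindent{\bf Proof of Theorem \ref{main1}}:
Theorem \ref{sym} specializes to an affine cell chain of $\H_K(r,n)$. By \cite[Theorem 3.12]{KX}, the simple modules correspond to the maximal ideals of the rings $K\otimes_BB_{\blam}$ modulo which the form is non-zero. As $F$ splits over $K$, they are the non-zero $D^\lam$, with $\lam$ taken modulo $\equiv$. The ideals below $J_{\blam}$ kill $S_K^\lam$, and $J_{\blam}$ kills its radical. So every composition factor $D^\mu$ of the radical has $\bar\mu>\blam$.

Let $m$ be the largest divisor of $p$ such that $F^\lam_\nu=G_\nu(u^m)$ in $K[u]$ for all $\nu$. Then $\prod_\nu G_\nu=\prod_i(u^{p/m}-x_i^p)$. The right side splits over $R$, so this factorization lifts to $R$. Hence $m=m(\lam)$ when $\lam$ is a chosen representative.

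Let $\lam\in\Lambda_K$. The radical is graded, so $D^\lam=\bigoplus_jD^{\lam,j}$. The summands are permuted cyclically by $T_0$, and so are non-zero. By the previous paragraph, the degrees of the homogeneous $g\in B_{\blam}$ with $\chi_\lam(g)\ne0$ in $K$ make up the subgroup $m\Z/p\Z$. So whenever $\deg(\xi_s\otimes\xi_t)$ is divisible by $m$, some element $g\,\xi_s\otimes\xi_t$ of degree zero acts as a non-zero multiple of $x\mapsto\langle\xi_t,x\rangle\xi_s$. These operators span $\prod_j\End_K(D^{\lam,j})$. Thus the $D^{\lam,j}$ are absolutely simple and, for fixed $\lam$, pairwise non-isomorphic.

Since $V_{\blam}$ is graded, $D^{\sigma\lam}$ is the twist of $D^\lam$ by $T_0\mapsto\eps T_0$. Hence the restriction of $D^\lam$ depends only on the $\approx$-class of $\lam$. Every simple module of the subalgebra $\H_K(r,p,n)$ is a composition factor of some $D^\lam$, so our list is complete.

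Suppose that $D^{\lam,j}\cong D^{\mu,i}$. The first ideal of the chain whose degree zero part acts non-trivially on $D^{\lam,j}$ is $J_{\blam}$. So $\blam=\bar\mu$. If $g\in B_{\blam}$ has degree divisible by $p$ and $x$ is an element of degree zero of the cell, then $gx$ acts as $\chi_\lam(g)x$. Hence $\chi_\lam(g)=\chi_\mu(g)$ in $K$ for such $g$. It follows that $\chi_\lam$ and $\chi_\mu$ vanish on the same homogeneous elements, and that their ratio on the others is a character of $m\Z/p\Z$. This character extends to $\Z/p\Z$, so it is given by a power of $\eps$. Thus $\lam\approx\mu$. The assertions on multiplicities follow from the first paragraph. \qed

\medskip
Conditions (F0)--(F2) define the FLOTW multipartitions of \cite{FLO}, up to $\equiv$. The next lemma is a version of Jacon's construction of $a$-sequences \cite{Ja}. Its order on nodes is the one noted in \cite[Lemma 4.8]{Hu}.

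Suppose that $q\ne1$ and that $\lam$ satisfies (F0)--(F2). Choose distinct numbers $\tau_c\in[0,1)$ such that $Q_c=Q_{c'}$ and $\tau_c>\tau_{c'}$ imply $\lam^{(c)}\supseteq\lam^{(c')}$. Call $j-i+\tau_c$ the \emph{height} of $(i,j,c)$.

\begin{lem}\label{word}
Some standard $\lam$-tableau has a residue sequence with the following property. If a standard $\mu$-tableau has the same residue sequence, then there is a bijection from the nodes of $\mu$ to those of $\lam$ which preserves residues and does not decrease heights.
\end{lem}

\begin{proof}
Conditions (F0) and (F1) say:

\smallskip
(C) Of two rows whose first cells have the same residue, the one with the higher first cell is at least as long.

\smallskip\noindent
We use induction on $|\lam|$, with $\tau$ fixed and assuming (C) and (F2). By (F2), there is a residue $a$ which ends a longest row, while $q^{-1}a$ does not. Call the cells $(i,\lam_i^{(c)}+1,c)$ of residue $a$ \emph{vacancies}; empty rows are allowed here. Let $j_0$ be the largest column containing a vacancy, or $1$ if there is none. Let $E$ be the set of row ends of residue $a$ in columns $\ge j_0$. It is non-empty by the choice of $a$.

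Every $x\in E$ is higher than every vacancy. Otherwise, sliding that vacancy down its diagonal to the column of $x$ would give a cell outside $\lam$ which contradicts (C). In particular $x=(i,j,c)$ is removable, since otherwise $(i+1,j+1,c)$ would be a vacancy.

Put $\lam'=\lam\setminus E$. Rows with the same first residue and the same length are shortened together, so $\lam'$ satisfies (C). No row of $\lam'$ of length at least $j_0$ ends in $a$. The rows of length $j_0-1$ gain only the end residue $q^{-1}a$, which already occurred if $j_0>1$. So $\lam'$ satisfies (F2). Take the sequence for $\lam'$, followed by $|E|$ copies of $a$.

Let $n_{a',t}(\mu)$ be the number of nodes of $\mu$ with residue $a'$ and height at least $t$. It suffices to show that $n_{a',t}(\mu)\le n_{a',t}(\lam)$. For $a'\ne a$ this is the induction hypothesis. If some vacancy has height at least $t$, then
$$n_{a,t}(\mu)\le n_{a,t}(\lam')+|E|=n_{a,t}(\lam).$$
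Otherwise, let $n_0$ be the number of all cells $(i,1,c)$ with residue $a$ and height at least $t$. Passing to left neighbours gives
$$n_{a,t}(\mu)\le n_{a/q,\,t-1}(\mu)+n_0\le n_{a/q,\,t-1}(\lam)+n_0=n_{a,t}(\lam).$$
This proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main2}}:
Let $\lam$ satisfy (F0)--(F2). By Theorem \ref{sym}, the joint eigenvalues of $X_1,\dots,X_n$ on any $S_K^\mu$ are the residue sequences of the standard $\mu$-tableaux. So the sequence of Lemma \ref{word} occurs in some composition factor $D^\mu$ of $S_K^\lam$. Then $\bar\mu\ge\blam$, and the lemma applies to every member of the $\equiv$-class of $\mu$.

We show by induction on $l$ that $\mu$ can be chosen in its class so that $\theta^l(\mu)=\theta^l(\lam)$, and that then $v^l(\mu)=v^l(\lam)$. Suppose that the $l$th weightings agree. Nodes with equal contents and residues lie in components with equal parameters. So, by (O2), the bijection of the lemma does not decrease positions. Thus $v^l(\mu)\le v^l(\lam)$, and (O1) forces equality. The bijection therefore preserves both positions and residues.

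At the next refinement, it follows that each value of the parameters occurs equally often in $A(\mu)$ and in $A(\lam)$. Permuting components with equal parameters inside the cluster, we can make $A(\mu)=A(\lam)$. This completes the induction. At the final stage $v^l$ determines the multipartition. So $\mu\equiv\lam$, and $D^\lam\ne0$.

By \cite{A2}, \cite{AM}, \cite{DM} and \cite{FLO}, the number of simple $\H_K(r,n)$-modules equals the number of FLOTW multipartitions of $n$. (When $q$ has infinite order, these are the ones for a root of unity of large order.) This is the number of $\equiv$-classes satisfying (F0)--(F2), which proves 1).

Let $\mathcal X_m$ be the set of these classes for which every $F_\nu^\lam$ has the form $G_\nu(u^m)$. The $G_\nu$ define a class of multipartitions of $n/m$ for the polynomial $\prod_i(u^{p/m}-x_i^p)$. The set of pairs $(Q_c,\lam^{(c)})$ is the full inverse image, under $Q\mapsto Q^m$, of the corresponding set for that class. Hence (F0)--(F2) for $\lam$ and $q$ are equivalent to (F0)--(F2) for the smaller class and $q^m$. If $q^m=1$, then (F2) fails. So $|\mathcal X_m|=N_m$ in all cases.

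By Theorem \ref{main1} and the identity $\sum_{m\mid k}\varphi(m)=k$, the number of simple modules is $\sum_{m\mid p}\varphi(m)\,|\mathcal X_m/\langle\eps\rangle|$. An element of order $t$ of $\langle\eps\rangle\subseteq K^\times$ has fixed set $\mathcal X_{\lcm(m,t)}$ in $\mathcal X_m$. Burnside's lemma gives 2). \qed

\section{Cellularity over the generic ring}

We recall the ungraded form of the definition in \cite{HMR}. A \emph{skew cellular basis} is a basis $\{c^a_{st}\}$, where $a$ runs over a poset and $s,t$ run over a finite set $T(a)$, with two properties. Left multiplication changes only $s$, with coefficients independent of $t$, modulo the cells beyond $a$. An anti-involution sends $c^a_{st}$ to $c^{\iota a}_{\iota t,\iota s}$, where $\iota$ is an involution of the poset together with mutually inverse bijections $T(a)\to T(\iota a)$. If $\iota$ is the identity, the basis is cellular in the sense of \cite{GL}. Our third main result is the following.

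\begin{thm}\label{main3}
Fix $p$ and $d$. The algebra $\H_R(r,p,n)$ is skew cellular over $R$ for every $n$ if and only if $p$ is $1$, $4$ or a prime. For $p=2$ it is cellular with respect to $*$. In particular, the Iwahori--Hecke algebra of type $D_n$ is cellular over $\Z[q,q^{-1}]$, with the anti-involution $T_w\mapsto T_{w^{-1}}$.
\end{thm}

We need two lemmas. For a composition $\alpha$ of $k$, let $\Lambda_\alpha$ be the ring of invariants of $\BS_\alpha$ in the polynomial ring over $\Z$ in $k$ variables. The first lemma is standard.

\begin{lem}\label{mackey}
The ring $\Lambda_\alpha\otimes_{\Lambda_{(k)}}\Lambda_\beta$ has a chain of graded ideals whose quotients are shifts of the modules $\Lambda_\gamma$. Here $\gamma$ runs over the non-negative integer matrices with row sums $\alpha$ and column sums $\beta$. The shift is a sum of products of entries of $\gamma$.
\end{lem}

\begin{proof}
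With degrees halved, this ring is the integral $GL_k(\mathbb C)$-equivariant cohomology of the product of the flag varieties of types $\alpha$ and $\beta$. The orbits are indexed by the matrices $\gamma$. The orbit of $\gamma$ has equivariant cohomology $\Lambda_\gamma$, and its codimension is a sum of products of entries of $\gamma$. There is no odd cohomology, so the Thom--Gysin sequences are short exact.
\end{proof}

\begin{lem}\label{parity}
If all multiplicities in $\blam$ are even, then the constant $\kappa$ of its cell is even.
\end{lem}

\begin{proof}
Specialize $q$ to $1$, and the $F_\nu$ to even real polynomials whose product has distinct real roots. The algebra becomes $\mathbb R^r\wr\BS_n$. The involution $*$ is positive on it and on its quotients, so a non-zero self-adjoint element has non-zero square. The ring $\mathbb R\otimes_BB_{\blam}$ is a product of copies of $\mathbb R$. Applying this to the component of $\xi_s\otimes\xi_s$ at the chosen point, we see that $\langle\xi_s,\xi_s\rangle$ does not vanish there. Elements of odd degree do vanish there, so $2d_s+\kappa$ is even.
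\end{proof}

\noindent{\bf Proof of Theorem \ref{main3}, existence}:
The case $p=1$ is in \cite{GL}, so let $p$ be $4$ or a prime. For a composition $\beta$ of $p$, let $C_\beta$ be the universal $\Z[\eps]$-algebra over which $u^p-1$ is a product of monic polynomials of degrees $\beta_i$. It is a $\Z/p\Z$-graded specialization of $\Lambda_\beta$, and is free over $\Z[\eps]$.

Apply Lemma \ref{mackey} to $R\otimes_BB_{\blam}$, using the factorization $F=\prod_i(u^p-x_i^p)$. After rescaling $u$ by $x_i$ in the $i$th factor, the quotients are $R\otimes C_{\beta^1}\otimes\dots\otimes C_{\beta^d}$. Further applications of the lemma filter these by modules $R\otimes C_\beta$. The chains survive specialization because their quotients are free. So $\H_R(r,n)$ has a chain of graded $*$-stable ideals whose quotients are $(R\otimes C_\beta)$-cells. If all parts of $\beta$ are even, then so are all the matrix entries and multiplicities which lead to it. The two lemmas then show that $\kappa$ is even.

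We give a skew cellular basis for the degree zero part of each quotient. Write $C=C_\beta$, with homogeneous components $C_i$.

\smallskip\noindent{\it Case 1.} Some part of $\beta$ is prime to $p$.
The constant term of that factor is a unit, so $C$ has a unit of degree $1$. After rescaling we may assume that $\kappa$ and all $d_s$ are zero. The degree zero part is then free over $R\otimes C_0$ on the $\xi_s\otimes\xi_t$.

The ring $C_0[1/p]$ is a product of copies of $\Z[\eps,1/p]$. Filter $C_0$ by the vanishing of successive coordinates. Each quotient is an ideal of $\Z[\eps]$ containing a power of $p$. As $p$ is a prime power, this ideal is generated by a power of $1-\eps$. Each such generator $g$ gives a cell $\{g\,\xi_s\otimes\xi_t\}$, on which $\iota$ is the identity.

\smallskip\noindent{\it Case 2.} $\beta=(p)$, so that $C=\Z[\eps]$.
Put $T(j)=\{s:d_s\equiv j\bmod p\}$ and $\iota j=-j-\kappa$. These sets have equal size, because $T_0$ is invertible. Choose mutually inverse bijections $\iota:T(j)\to T(\iota j)$, equal to the identity if $\iota j=j$. The elements $\xi_s\otimes\xi_{\iota t}$, for $s,t\in T(j)$, give $p$ incomparable cells. If $p=2$, then $\iota$ is the identity, because $\kappa$ is even.

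\smallskip\noindent{\it Case 3.} $p=4$ and $\beta=(2,2)$.
Let the first factor be $u^2-e_1u+e_2$, and put $z=e_1e_2$. The ring $C$ has basis $1,e_1,e_2,e_1^2,e_1e_2,e_2^2$. Evaluating at the six pairs of fourth roots of unity gives $e_2^4=1$ and $(1+e_2^2)e_1=0$. Hence $C_0$, $C_3$, $C_2$ have bases $\{1,1+e_2^2\}$, $\{z\}$, $\{z^2,e_2\}$, respectively. Using the unit $e_2$, we may assume that $\kappa=0$ and $d_s\in\{0,1\}$. The degree zero part then has a basis made of three families:
\begin{gather*}
(1+e_2^2)\,\xi_s\otimes\xi_t\quad(d_s=d_t=0),\\
z^{d_s}\xi_s\otimes z^{d_t}\xi_t\quad(\text{all }s,t),\\
e_2\,\xi_s\otimes\xi_t\quad(d_s=d_t=1).
\end{gather*}
An element of $\H_R(r,p,n)$ acts on $V$ by a matrix whose $(s',s)$ entry is in $R\otimes C_{d_s-d_{s'}}$. The relations above show that each family is a cell modulo the preceding ones. Again $\iota$ is the identity.

\smallskip
It remains to lift these bases so that $*$ permutes them exactly. Suppose that this has been done for the preceding ideal $J$. Lift the elements not fixed by $*$ in pairs. If $c$ lifts a fixed element, then $c^*-c\in J$ is anti-invariant. Since $*$ permutes a basis of $J$ and $R$ has no $2$-torsion, $c^*-c=x^*-x$ for some $x\in J$. Replace $c$ by $c-x$. This gives the required basis. Type $D_n$ is the case $p=2$, $d=1$, $x_1=1$. \qed

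\medskip\noindent{\bf Proof of Theorem \ref{main3}, non-existence}:
Let $p\ne4$ be composite. Take $n$ to be an odd prime divisor of $p$ if there is one, and $n=4$ otherwise. Let $\mathfrak l$ be a prime of $\Z[\eps]$ dividing $p/n$. Let $\mathcal O$ be the completed localization of $R$ at $\mathfrak lR$. It is a discrete valuation ring, and $q,x_1,\dots,x_d$ are algebraically independent in its residue field. Over its fraction field the algebras are semisimple (\cite{A1}, \cite{A3}), and the simple modules are the Specht modules.

Identify an $n$-element set of roots of $u^p-x_1^p$ with the multipartition having one node in each corresponding component. Let $e_j$ be the elementary symmetric functions. Let $\mathcal S$ consist of those sets on which $e_1,\dots,e_{n-1}$ vanish modulo $\mathfrak l$. It contains the $\sigma$-orbit $O_0$ of the cosets of the group of $n$th roots of unity. It also contains a free orbit. To obtain one, multiply one element of a coset by a $p$th root of unity which is $\equiv1$ modulo $\mathfrak l$ and is not an $n$th root of unity.

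Central characters modulo $\mathfrak l$ separate $\mathcal S$ from the other multipartitions. So $\mathcal S$ defines a central idempotent of degree zero in $\H_{\mathcal O}(r,n)$. Let $f$ be its product with the idempotent multiple of $\sum_{w\in\BS_n}T_w$. Then $f$ has rank one on $S^\lam$ for $\lam\in\mathcal S$.

By the Satake isomorphism, $C=f\H_{\mathc O}(r,n)f$ is the graded ring of functions on $\mathcal S$ generated by $e_1,\dots,e_n$. It is a direct factor of the universal $\mathcal O$-algebra for monic factors of degree $n$ of $u^p-x_1^p$. Put $\mathfrak b=(e_1,\dots,e_{n-1})$. Then $C/\mathfrak b\cong\mathcal O[t]/(t^{p/n}-x_1^p)$ is torsion-free and reduced. Hence $\mathfrak b$ is the ideal of all functions vanishing on $O_0$.

Suppose that $\H_{\mathcal O}(r,p,n)$ is skew cellular. It then has a chain of pure ideals with quotients $E\otimes_{\mathcal O}E'$, one for each simple module over the fraction field. Here $E$ and $E'$ are lattices in that module and in its dual. Among the free orbits in $\mathcal S$, let $O$ be the one whose ideal $J$ is largest. Fix a point of $O$, and let $o(c)$ be the valuation of $c\in C$ at this point.

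Put $f_i=T_0^ifT_0^{-i}$. The elements of $f_i\H_{\mathcal O}(r,p,n)f_j$ are the $T_0^icT_0^{-j}$ with $c\in C_{j-i}$. For each orbit, $f_j$ acts non-trivially on exactly one of its Specht modules. So such an element lies in $J$ exactly when $c$ vanishes on a certain set $Y_j$ of non-free orbits, which depends only on $j$ modulo $p$. Put
$$o_{ij}=\min\{o(c):c\in C_{j-i},\ c|_{Y_j}=0\}.$$
On the module of $O$, the element $T_0^icT_0^{-j}$ acts as the value of $c$ times $T_0^ifT_0^{-j}$. The latter is the tensor product of a vector depending only on $i$ and a covector depending only on $j$. Also $f_iJf_j$ has image $f_iE\otimes E'f_j$. Therefore
\begin{equation}\label{rankone}
o_{ij}=a_i+b_j
\end{equation}
for two integer sequences of period $p$.

\smallskip\noindent{\it Case 1.} $n$ is an odd prime.
The only non-free orbit is $O_0$. If $n\nmid j-i$, then $C_{j-i}\subseteq\mathfrak b$, so $o_{ij}$ is positive and depends only on $j-i$. By \eqref{rankone},
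$$b_{j+1}-b_j=a_i-a_{i+1}=o_{02}-o_{01}\qquad\text{for all }i,j .$$
By periodicity these differences vanish, so all $o_{ij}$ have one value $w>0$. Hence $o\ge w$ on $\mathfrak b$. Since $o_{00}>0$, we have $O_0\in Y_0$. But $C_0\cap\mathfrak b\subseteq\mathfrak b^2$, so $o_{00}\ge2w$. This is a contradiction.

\smallskip\noindent{\it Case 2.} $n=4$, and $p\ge8$ is a power of $2$.
The ideal $\mathfrak a=(e_1,e_3)$ vanishes on all non-free orbits and contains all elements of odd degree. So for odd $j-i$, the number $o_{ij}$ depends only on $j-i$. Arguing as in Case 1 with $o_{03}-o_{01}$, we see that $(a_i)$ and $(b_j)$ have period $2$. Thus $o_{ij}=w:=\min o(\mathfrak a)$ whenever $j-i$ is odd. By \eqref{rankone}, $o_{00}+o_{11}=2w$. Also $o_{11}=o_{13}>0$, since $C_2\subseteq\mathfrak b$. Hence $o_{i0}=o_{00}<2w$ for all even $i$.

Take $i=0$ if $O_0\in Y_0$, and $i=2$ otherwise. Choose $c$ attaining $o_{i0}$. In both cases $c\in\mathfrak b$. Since $c$ has even degree, $c=e_2c'+c''$ with $c'\in C_{-i-2}$ and $c''\in\mathfrak a^2$. The function $e_2$ vanishes on no non-free orbit except $O_0$, and if $i=0$ then $c'$ vanishes on $O_0$ because of its degree. So $c'$ vanishes on $Y_0$. As $o(c)<2w\le o(c'')$, we obtain
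$$o_{i+2,0}\le o(c')=o(c)-o(e_2)<o_{i0},$$
a contradiction. \qed

\medskip
For composite $p\ne4$ we have not determined every $n$ for which a skew cellular basis over $R$ exists. Theorems \ref{main1} and \ref{main2} hold for all $p$ and $n$.

\begin{thebibliography}{99}

\bibitem{A1} S. Ariki, Representation theory of a Hecke algebra of $G(r,p,n)$, {\em J. Algebra} {\bf 177} (1995), 164--185.

\bibitem{A2} S. Ariki, On the classification of simple modules for cyclotomic Hecke algebras of type $G(m,1,n)$ and Kleshchev multipartitions, {\em Osaka J. Math.} {\bf 38} (2001), 827--837.

\bibitem{A3} S. Ariki, On the semi-simplicity of the Hecke algebra of $(\Z/r\Z)\wr\BS_n$, {\em J. Algebra} {\bf 169} (1994), 216--225.

\bibitem{AK} S. Ariki and K. Koike, A Hecke algebra of $(\Z/r\Z)\wr\BS_n$ and construction of its irreducible representations, {\em Adv. Math.} {\bf 106} (1994), 216--243.

\bibitem{AM} S. Ariki and A. Mathas, The number of simple modules of the Hecke algebras of type $G(r,1,n)$, {\em Math. Z.} {\bf 233} (2000), 601--623.

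\bibitem{Bo} C. Bowman, The many integral graded cellular bases of Hecke algebras of complex reflection groups, {\em Amer. J. Math.} {\bf 144} (2022).

\bibitem{BM} M. Brou\'e and G. Malle, Zyklotomische Heckealgebren, {\em Ast\'erisque} {\bf 212} (1993), 119--189.

\bibitem{BK} J. Brundan and A. Kleshchev, Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras, {\em Invent. Math.} {\bf 178} (2009), 451--484.

\bibitem{DJM} R. Dipper, G. James and A. Mathas, Cyclotomic $q$-Schur algebras, {\em Math. Z.} {\bf 229} (1998), 385--416.

\bibitem{DM} R. Dipper and A. Mathas, Morita equivalences of Ariki--Koike algebras, {\em Math. Z.} {\bf 240} (2002), 579--610.

\bibitem{FLO} O. Foda, B. Leclerc, M. Okado, J.-Y. Thibon and T. Welsh, Branching functions of $A_{n-1}^{(1)}$ and Jantzen--Seitz problem for Ariki--Koike algebras, {\em Adv. Math.} {\bf 141} (1999), 322--365.

\bibitem{Ge} M. Geck, Hecke algebras of finite type are cellular, {\em Invent. Math.} {\bf 169} (2007), 501--517.

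\bibitem{GJ} G. Genet and N. Jacon, Modular representations of cyclotomic Hecke algebras of type $G(r,p,n)$, {\em Int. Math. Res. Not.} (2006), 1--18.

\bibitem{GKV} V. Ginzburg, M. Kapranov and E. Vasserot, Residue construction of Hecke algebras, {\em Adv. Math.} {\bf 128} (1997), 1--19.

\bibitem{GL} J. Graham and G. Lehrer, Cellular algebras, {\em Invent. Math.} {\bf 123} (1996), 1--34.

\bibitem{Hu} J. Hu, The number of simple modules for the Hecke algebras of type $G(r,p,n)$ (with an appendix by X. Cui), arXiv:math/0601572.

\bibitem{HM} J. Hu and A. Mathas, Graded cellular bases for the cyclotomic Khovanov--Lauda--Rouquier algebras of type $A$, {\em Adv. Math.} {\bf 225} (2010), 598--642.

\bibitem{HMR} J. Hu, A. Mathas and S. Rostam, Skew cellularity of the Hecke algebras of type $G(\ell,p,n)$, {\em Represent. Theory} {\bf 27} (2023); arXiv:2106.11459.

\bibitem{Ja} N. Jacon, On the parametrization of the simple modules for Ariki--Koike algebras at roots of unity, {\em J. Math. Kyoto Univ.} {\bf 44} (2004), 729--767.

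\bibitem{KL} M. Khovanov and A. Lauda, A diagrammatic approach to categorification of quantum groups I, {\em Represent. Theory} {\bf 13} (2009), 309--347.

\bibitem{KX} S. Koenig and C. Xi, Affine cellular algebras, {\em Adv. Math.} {\bf 229} (2012), 139--182.

\bibitem{W1} B. Webster, Rouquier's conjecture and diagrammatic algebra, {\em Forum Math. Sigma} {\bf 5} (2017), e27.

\bibitem{W2} B. Webster, On graded presentations of Hecke algebras and their generalizations, {\em Algebr. Comb.} {\bf 3} (2020), 1--38.

\end{thebibliography}

\end{document}
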